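# Commuting vector fields on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rank of a closed manifold, in the sense of Milnor, is the largest number of commuting vector fields on it that are linearly independent at every point. We prove that $S^n$ has rank at least $k$ whenever $2^k$ is a proper divisor of $n+1$. Thus $S^7$ carries a locally free action of $\mathbb R^2$, the ranks of spheres are unbounded, and Adams' bound is attained by commuting fields up to a factor of about two. We also show that for every closed manifold $L$ of positive rank, the rank of $L\times S^q$ grows linearly in $q$.

## 1. Introduction

Manifolds and vector fields are $C^\infty$. The *span* of a closed manifold $M$ is the largest number of pointwise independent vector fields on $M$. Its *rank* is the largest number of such fields that commute. Equivalently, it is the largest $k$ for which $\mathbb R^k$ acts locally freely on $M$. Milnor introduced the rank in 1963; see [11].

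### Previous results

Write $n+1=2^v\cdot(\text{odd})$ and $v=4a+b$ with $0\le b\le3$. Adams [1] proved that
$$\operatorname{span}S^n=8a+2^b-1\le 2v+1 .$$
So $S^n$ has rank $0$ for $n$ even and rank $1$ for $n\equiv1\pmod 4$. Lima [9] proved that $S^3$ has rank $1$, although it is parallelizable. For the remaining spheres $S^7,S^{11},S^{15},\dots$, the best lower bound I know of in the literature is the trivial bound $1$. Torus actions cannot improve it, since a torus acting on a sphere has an orbit of dimension at most one.

Rosenberg [12] proved that $S^1\times S^2$ has rank $1$. Closed orientable $n$-manifolds of rank $n-1$ are torus bundles over tori, by Rosenberg–Roussarie–Weil [13] and Chatelet–Rosenberg [4]. Milnor asked whether rank is additive under products. Turiel and Wasserman [15] showed that it is not, using products of torus bundles.

### New results

**Theorem A.** *If $2^k$ is a proper divisor of $n+1$, then $\operatorname{rank}S^n\ge k$.*

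With the theorems of Adams and Lima, this has two consequences.

* The sphere $S^n$ admits a locally free action of $\mathbb R^2$ if and only if $n\equiv3\pmod4$ and $n\ne3$.
* For every $n$ we have $v-1\le\operatorname{rank}S^n\le 2v+1$. The lower bound improves to $v$ when $n+1$ is not a power of $2$.

Call a compact connected manifold an *$h$-handlebody* if it is built from handles of index at most $h$.

**Theorem B.** *Let $V$ be an $(n+1)$-dimensional $h$-handlebody with $\chi(V)=0$. If $h\ge k+2$ and $n\ge2h+k+2$, then $\operatorname{rank}\partial V\ge k$.*

There is no hypothesis on the fundamental group or the tangent bundle of $V$.

**Corollary C.** *(i) If $L$ is a closed connected $\ell$-manifold with $\chi(L)=0$, then*
$$\operatorname{rank}(L\times S^q)\ \ge\ \min\left\{q-\ell-2,\ \left\lfloor\tfrac{q+\ell}3\right\rfloor-2\right\}.$$
*(ii) If $p$ is odd and $q\ge2^{k+1}+k+1$, then $\operatorname{rank}(S^p\times S^q)\ge k$.*

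Since $\operatorname{rank}S^q=O(\log q)$, additivity fails for $L\times S^q$ for every $L$ of positive rank and all large $q$, with a defect linear in $q$. Proposition 5 also gives the small simply connected counterexample $S^3\times S^4$.

We do not determine the exact rank of any sphere of rank greater than one. For example, the rank of $S^{11}$ is $2$ or $3$, and we do not know which.

### Method

Section 3 constructs two commuting fields on $S^{4m+3}$, $m\ge1$. We first make them independent away from two embedded torus bundles, and then use the fact that torus bundles have rank at least two. Section 4 shows that suitable actions survive low-index surgeries whose trace has relative Euler characteristic zero. Sections 5 and 6 deduce the theorems.

Three older ideas enter. Turning a field into the direction normal to a hypersurface is a form of Reeb's turbulization, and it appears in [15, Lemma 1]. Patching local torus actions is in the spirit of the F-structures of Cheeger and Gromov [5]. Lemma 7 is a torus version of Asimov's grouping of handles into round handles [2].

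## 2. Gluing

A *$k$-system* is an ordered $k$-tuple of commuting, pointwise independent vector fields. Fields on a factor of a product are regarded as fields on the product. Put $T^k=\mathbb R^k/\mathbb Z^k$.

A *block* of a $k$-system on $M$ is a nonempty codimension-zero submanifold $B\times T^k\subset M$ on which the system is $(\partial_{\theta_1},\dots,\partial_{\theta_k})$. We identify its *base* $B$ with $B\times\{0\}$.

**Lemma 1.** *Let $X,X'$ be $k$-systems that together form a $2k$-system. Let $\sigma$ be a function annihilated by all $2k$ fields. Then $(1-\sigma)X+\sigma X'$ is a $k$-system.*

This is immediate.

Let $N$ be closed, and let $t$ be the last coordinate on $N\times\mathbb R$. Two translation-invariant $k$-systems on $N\times\mathbb R$ *can be joined* if some $k$-system equals the first for $t\ll0$ and the second for $t\gg0$. This relation is transitive. It lets us glue systems across a hypersurface by inserting a collar. All joins below exist in both orders.

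**Lemma 2.** *(a) If $(Z_1,\dots,Z_{k-1},Y)$ is a $k$-system on $N$, it can be joined to $(Z_1,\dots,Z_{k-1},\pm\partial_t)$.*

*(b) Two $k$-systems on $N$ that differ in only one entry can be joined.*

*Proof.* For (a), take the last field to be $a(t)Y+b(t)\partial_t$ with $(a,b)$ nowhere zero. For (b), turn the entry in question into $\partial_t$ in this way, and then into its new value. ∎

**Lemma 3.** *Let $k\ge2$, let $A,A'$ be closed manifolds, and let $X'$ be a $(k-1)$-system on $A'$. On $A\times A'\times\mathbb R$, each of the following can be joined to $(X',\pm\partial_t)$, for any choice of signs:*

*(a) $(X,\pm\partial_t)$, where $X$ is any $(k-1)$-system on $A$;*

*(b) any $k$-system on $A$.*

*Proof.* By Lemma 2(a), part (b) follows from (a), and for (a) it suffices to join $(X,X_1')$ to $(X',X_1)$. These are independent $k$-tuples in the vector space of constant linear combinations of the entries of $X$ and $X'$. Every independent $k$-tuple in that space is a $k$-system. By Steinitz exchange and elementary column operations, any two are connected by changing one entry at a time. Apply Lemma 2(b). ∎

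We also use Hopf's extension theorem. A nowhere zero field given near the boundary of a compact connected manifold extends without zeros if some extension with isolated zeros has index sum zero. If the field is everywhere outward, or everywhere tangent, along the boundary, that index sum is the Euler characteristic.

## 3. Two commuting fields

**Lemma 4.** *Let $N$ be a closed manifold of rank at least $2$, and let $c\ge4$ be even. Let $X,Y$ be commuting fields on $N$ with $X$ nowhere zero. Let $V$ be a field on $D^c$ whose only zero is the origin. Then $N\times D^c$ has a $2$-system equal to $(X,Y+V)$ near the boundary.*

*Proof.* Multiply $Y$ by a function on $D^c$ that is $1$ near the boundary and $0$ near the origin, and pass to a smaller disc. This reduces us to the case $Y=0$.

Let $e$ be the index of $V$. Choose a compact codimension-zero submanifold $P\subset\operatorname{int}D^c$ with $\chi(P)=e$ and connected complement. A regular neighbourhood of a suitable finite graph will do. By Hopf's theorem, $V$ extends from a neighbourhood of $\partial D^c$ to a nowhere zero field on $D^c\setminus\operatorname{int}P$ that points out of $P$ along $\partial P$. Together with $X$, it gives a $2$-system outside $N\times P$, equal to $(X,\partial_t)$ on a collar of $N\times\partial P$.

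The closed odd-dimensional manifold $\partial P$ has a nowhere zero field $Z$. Let $(X',Y')$ be a $2$-system on $N$. Lemma 2, applied to $N\times\partial P$, joins in succession
$$(X,\partial_t),\quad (X,Z),\quad (X',Z),\quad (X',Y').$$
The last system extends over $N\times P$. ∎

**Proposition 5.** *Let $M\to B$ be a principal circle bundle with $M$ closed and simply connected. Suppose that $B$ is spin, has even dimension $b\ge6$, and has even Euler characteristic. Then $M$ has a $2$-system with a block.*

This applies to $S^{4m+3}\to\mathbb{CP}^{2m+1}$ for $m\ge1$, and to $S^3\times S^4\to S^2\times S^4$.

*Proof.* **Step 1: the first field.** Let $\alpha$ generate the circle action. In a chart of $B$, rotate a $(b-1)$-disc to obtain a solid torus $S^1\times\{x\in\mathbb R^{b-1}:|x|\le3\}$, with angular coordinate $\theta$. Trivialize the bundle over the chart, with fibre coordinate $s$. Over the solid torus we then have coordinates $(s,\theta,x)$ with $\alpha=\partial_s$. Put $\beta=\partial_\theta$ and
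$$X=(1-\lambda(|x|))\,\alpha+\lambda(|x|)\,\beta ,$$
where $\lambda=1$ near $[0,1]$ and $\lambda=0$ near $[2,3]$. Extend $X$ by $\alpha$ to all of $M$.

Call $\{1\le|x|\le2\}\subset M$ the *shell*. On each side of the shell, $X$ generates a free circle action. The quotients are
$$B_{\rm in}=S^1_s\times D^{b-1},\qquad B_{\rm out}=B\setminus\{|x|<2\}.$$
They satisfy $\chi(B_{\rm in})=0$ and $\chi(B_{\rm out})=\chi(B)$.

**Step 2: two invariant $3$-manifolds.** In an equatorial disc $D^2\subset D^{b-1}$, choose three disjoint, non-nested, properly embedded arcs that are radial near their six endpoints. Their products with $S^1_s$ are three annuli in $S^1_s\times D^2$. Add a small handle to the first annulus, and join the other two by a tube. We obtain disjoint orientable surfaces $F_1$, a torus with two holes, and $F_2$, a sphere with four holes.

Thus $\chi(F_j)=-2$, and $F_j$ has $2j$ boundary circles, each of the form $S^1_s\times\{p\}$. Put $c=b-2$. Since $F_j$ is two-sided in $S^1_s\times D^2$, it has a tubular neighbourhood $F_j\times D^c\subset B_{\rm in}$. We may arrange that, near each boundary circle, $D^c$ is a fixed small disc about $p$ in the sphere $S^{b-2}$ of directions $x/|x|$.

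For each endpoint $p$ belonging to $F_j$, choose a disc $\Delta_p\subset B_{\rm out}$ bounded by $S^1_\theta\times\{2p\}$ and radial near its boundary. We require that the section $s=j\theta$ over $\partial\Delta_p$ extend over $\Delta_p$. This is possible because $B_{\rm out}$ is simply connected and both maps
$$\pi_2(B_{\rm out})\to\pi_2(B)\to\pi_1(S^1)$$
are onto, the second because $\pi_1M=0$. By general position, the six discs are embedded and disjoint.

The constant frame of $T_pS^{b-2}$ along $\partial\Delta_p$ extends to a normal frame of $\Delta_p$. Indeed, since $B$ is spin, a loop of tangent frames has a well-defined class in $\mathbb Z/2$, which vanishes exactly when the loop extends over a spanning disc. Let $\partial_r$ be the radial field. The loop $(\partial_\theta,\partial_r,\text{constant frame})$ rotates once relative to the chart, so it has class $1$. The loop $(\partial_\theta,\partial_r,\text{a normal frame of }\Delta_p)$ also has class $1$. Since $\pi_1SO(b-2)\to\pi_1SO(b)$ is an isomorphism, the two normal frames are homotopic.

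Let $N_j\subset M$ be the union of

* the preimage $F_j\times S^1_\theta$ of $F_j$,
* the pieces $T^2\times\{rp:1\le r\le2\}$ of the shell, and
* the solid tori over the discs $\Delta_p$,

where $p$ runs over the endpoints belonging to $F_j$. Then $N_1$ and $N_2$ are closed $3$-manifolds. They have disjoint tubular neighbourhoods $N_j\times D^c$ in which $X$ is a field on the first factor. In particular they are orientable.

**Step 3: each $N_j$ is a torus bundle.** The circle-valued function $s-j\theta$ is a submersion on $N_j\cap\{|x|\le2\}$, because $\partial_\theta$ is tangent to $N_j$ there. By the choice of $\Delta_p$, it extends over each solid torus as the fibre coordinate of a trivialization. So $N_j$ fibres over the circle.

The fibre is a $j$-fold cover of $F_j$, capped off by discs. Each boundary circle of $F_j$ has degree $\pm1$ in $s$. Hence the cover is connected and has $2j$ boundary circles. The fibre is therefore connected and orientable, with Euler characteristic $-2j+2j=0$. It is a torus.

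An orientable torus bundle over the circle has rank at least $2$ [13; 15, Lemma 1]. One uses a linear frame on each fibre, varying along a path in $GL_2^+(\mathbb R)$ from the identity to the monodromy.

**Step 4: the second field.** Let $V_j$ be a field on $D^c$ whose only zero is the origin, with index $e_j$, where
$$e_1=-\chi(B)/2,\qquad e_2=\chi(B)/2 .$$
Choose a field $\bar V$ on $S^{b-2}$ that equals $V_j$ near each endpoint belonging to $F_j$ and vanishes on some open set away from these points. Near the shell put
$$Y=\alpha-\beta+\bar V .$$
This field commutes with $X$ and is independent of it.

Extend $\alpha-\beta$ from a neighbourhood of the shell in $N_j$ to a field $Y_j$ on $N_j$ that is invariant under the two circle actions on their respective pieces. Choose it so that its projections to $F_j$ and to the discs $\Delta_p$ have isolated zeros. These projections are nonzero and tangent along the boundaries. Their index sums are therefore $-2$ on $F_j$ and $1$ on each $\Delta_p$. Near $N_j$ put $Y=Y_j+V_j$, which agrees with the definition near the shell.

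Now $Y$ projects to a field near $\partial B_{\rm in}\cup F_1\cup F_2$ and to a field near $\partial B_{\rm out}\cup\bigcup_p\Delta_p$. Both are nonzero and tangent along the boundary. Their index sums are
$$-2e_1-2e_2=0=\chi(B_{\rm in}),\qquad 2e_1+4e_2=\chi(B)=\chi(B_{\rm out}).$$
The complements of regular neighbourhoods of these sets are connected. By Hopf's theorem, both fields extend over their bases without further zeros. Lift the extensions to circle-invariant fields that agree with $Y$ near the shell and near $N_1\cup N_2$.

We now have commuting fields $X,Y$ on $M$ that are independent outside $N_1\cup N_2$. Lemma 4, applied near $N_1$ and $N_2$, turns them into a $2$-system. On an open part of the shell where $\lambda=0$ and $\bar V=0$, the system is $(\alpha,\alpha-\beta)$. This gives a block. ∎

## 4. A surgery theorem

Write $\tau$ for the stable tangent bundle. We use the following standard facts about stable thickenings, due to Mazur [10] and Wall [16]. Let $h\ge3$.

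**(T1)** Let $K$ be a finite connected complex of dimension at most $h$, let $\xi$ be a stable vector bundle on $K$, and let $m\ge2h$. There are an $m$-dimensional $h$-handlebody $N$ and a simple homotopy equivalence $K\to N$ that pulls $\tau N$ back to $\xi$.

**(T2)** Let $m\ge2h+1$. If a map from an $m$-dimensional $h$-handlebody $N$ to an $m$-manifold $N'$ pulls $\tau N'$ back to $\tau N$, then it is homotopic to an embedding in the interior of $N'$.

**(T3)** If in (T2) $N'$ is also an $h$-handlebody and the map is a simple homotopy equivalence, then $N$ and $N'$ are diffeomorphic.

Here (T1) follows by attaching one suitably framed handle for each cell. Fact (T2) follows from immersion theory [8] and general position on a spine, and (T3) then follows from the $s$-cobordism theorem.

### 4.1. A block inside a ball

**Lemma 6.** *Let $Q=D^2\times T^k$, with coordinates $(u,\theta)$. There is a $k$-system $\Xi$ on $Q$ that equals $(\partial_{\theta_1},\dots,\partial_{\theta_k})$ for $|u|\ge\frac12$ and has a block contained in the interior of a closed ball $O\subset\{|u|<\frac12\}$.*

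*Proof.* Fix a closed arc $I\subset S^1$. For $i=0,\dots,k$ we construct a system with a block parametrized by
$$(\delta,\theta)\mapsto(\psi_i(\delta,\theta_1,\dots,\theta_i),\theta_{i+1},\dots,\theta_k),$$
where $\psi_i:D^2\times T^i\to D^2_{1/4}\times I^i$ is an embedding. For $i=0$ take the standard system.

Given the system for $i$, work in the coordinates of its block. Choose an annulus $J\times S^1\subset\operatorname{int}D^2$ with angular coordinate $\varphi$. Choose a bump function $\lambda$ on $J$ that equals $1$ on a subinterval $J_0$. Replace $\partial_{\theta_{i+1}}$ by $(1-\lambda)\partial_{\theta_{i+1}}+\lambda\partial_\varphi$.

The new system has a block with torus coordinates $(\theta_1,\dots,\theta_i,\varphi,\theta_{i+2},\dots,\theta_k)$. Its base is a disc in $J_0\times I$, where $\theta_{i+1}\in I$. This block has the required form for $i+1$. For $i=k$ it lies in $D^2_{1/4}\times I^k$. ∎

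### 4.2. Round cells

Fix $k\ge1$. For $a\ge1$ put $\Theta_a=(T^k\times S^{a-1})/(T^k\times\mathrm{pt})$. To *attach a round cell of index $a$* to a based complex $Z$ is to form $Z\cup_f(T^k\times D^a)$, where $f:T^k\times S^{a-1}\to Z$ sends $T^k\times\mathrm{pt}$ to the base point. The round cell has dimension $a+k$.

The result is the reduced mapping cone of a map $\Theta_a\to Z$. In particular, the characteristic map of $T^k\times D^a$ is null-homotopic. The collapse maps $T^k\to T^I\to S^{|I|}$ give the usual splitting
$$\Sigma\Theta_a=\Theta_{a+1}\simeq\bigvee_{I\subset\{1,\dots,k\}}S^{a+|I|}.\tag{1}$$

Call a finite CW pair $(K^+,K)$ *$h$-admissible* if $K$ is connected, $\dim K^+\le h$, $\chi(K^+)=\chi(K)$, and all cells of $K^+\setminus K$ have dimension at least $2$.

**Lemma 7.** *Let $h\ge k+2$ and let $(K^+,K)$ be $h$-admissible. By successively attaching round cells of dimension at most $h$ to $K$, one can obtain a complex that is simple homotopy equivalent to $K^+$ relative to $K$.*

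*Proof.* We realize two moves on a connected complex $Z$, each by two round cells.

*Move 1.* Let $1\le j\le h-1$, and let $e$ be a $(j+1)$-cell with any attaching map into $Z$. We pass from $Z$ to $(Z\cup e)\vee S^j$.

Put $a=\max(1,j-k)$, so that $a\le j\le a+k\le h-1$. A round cell of index $a$, attached by the constant map, gives $Z\vee\Theta_{a+1}$. Using (1), attach a round cell of index $a+1$ as follows. On one summand $S^j$ use the attaching map of $e$, homotoped to be based. On all other summands use the inclusion. The result is equivalent to $(Z\cup e)\vee S^j$.

*Move 2.* Let $1\le j\le h-2$. We pass from $Z\vee S^j\vee S^{j+1}$ to $Z$.

Put $a=\max(1,j+1-k)$, so that $a+k\le h-1$. Choose $I$ with $|I|=j+1-a\ge1$. Attach a round cell of index $a$ by the corresponding collapse map $q:\Theta_a\to S^j$. This replaces $S^j$ by the mapping cone $C_q$. Since $q$ is onto in homology, the composite
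$$C_q\to\Sigma\Theta_a\to\bigvee_{J\ne I}S^{a+|J|}$$
is a homology isomorphism. For $a\ge2$, the space $C_q$ is simply connected. For $a=1$, it is the wedge of $S^1$ and the simply connected cone of $T^k\to S^j$. In both cases Whitehead's theorem identifies $C_q$ with the displayed wedge. Thus $C_q\vee S^{j+1}\simeq\Theta_{a+1}$, and a round cell of index $a+1$ cones this summand off.

The equivalences used come from homotopies of attaching maps, cancellations of cells, and equivalences between complexes with fundamental group $1$ or $\mathbb Z$. These groups have trivial Whitehead group. So the equivalences are simple, by the sum formula [6].

Now attach all cells of $K^+\setminus K$ by Move 1. We obtain the wedge of $K^+$ with $p_j$ copies of $S^j$ for each $1\le j\le h-1$, where $p_j$ is the number of $(j+1)$-cells of $K^+\setminus K$. The condition on Euler characteristics says that $\sum p_jt^j$ vanishes at $t=-1$. Hence
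$$\sum p_jt^j+(1+t)P_-(t)=(1+t)P_+(t),$$
where $P_\pm$ have nonnegative integer coefficients and involve only $t,\dots,t^{h-2}$. Add the pairs $S^j\vee S^{j+1}$ counted by $P_-$, using Move 1 with constant attaching maps. Then remove the pairs counted by $P_+$, using Move 2. ∎

### 4.3. Surgery on a block

**Theorem 8.** *Let $h\ge k+2$ and $n\ge2h+k+2$. Let $W$ be a compact $(n+1)$-manifold whose boundary has a $k$-system with a block $B\times T^k$. Let $(K^+,K)$ be $h$-admissible, let $g:K\to B$ be a map, and let $\xi$ be a stable vector bundle on $W\cup_gK^+$ extending $\tau W$.*

*Then one can attach handles of index at most $h$ to $W$ to obtain a manifold $W^+$ with the following properties.*

1. *The inclusion of $W$ extends to a simple homotopy equivalence $W\cup_gK^+\to W^+$ that pulls $\tau W^+$ back to $\xi$.*
2. *The boundary $\partial W^+$ has a $k$-system with a block.*
3. *The part of $\partial W$ outside $B\times T^k$, and the system on that part, are unchanged.*

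*Proof.* By Lemma 7 we may replace $K^+$ by the last term of a sequence $K=K_0\subset\dots\subset K_r$, where each step attaches a round cell of dimension at most $h$. We construct inductively:

* a manifold $W_i\supset W$;
* a simple homotopy equivalence $e_i:W\cup_gK_i\to W_i$, extending the inclusion, with $e_i^*\tau W_i\cong\xi$;
* a $k$-system on $\partial W_i$ with a block $B_i\times T^k$;
* a map $g_i:K_i\to B_i$ that is homotopic in $W_i$ to $e_i|K_i$.

For $i=0$ these are given. Each step takes place inside the current block, which ensures property 3. Suppose that $K_{i+1}=K_i\cup_f(T^k\times D^a)$. Put $R=T^k\times S^{a-1}$, so that $\dim R\le h-1$.

**The handle.** We have $\dim B_i=n-k\ge2h+2$. By (T1) and (T2), there is a codimension-zero submanifold $G\times D^2\subset\operatorname{int}B_i$ such that $g_i$ is homotopic to a map into $G\times\{0\}$. Rename this map $g_i:K_i\to G$. The block now contains $G\times Q$, with $Q$ as in Lemma 6.

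Since $\dim G\ge2h$, the map $g_if$ is homotopic to an embedding $R\subset\operatorname{int}G$. Fix such a homotopy $H$. The bundle $\xi$ pulls back trivially to $T^k\times D^a$, and $R$ is stably parallelizable. So the normal bundle of $R$ in $G$ is stably trivial. Its rank $c$ exceeds $\dim R$. Therefore it is trivial, and every stable trivialization comes from a framing. Choose a framing, which gives $R\times D^c\subset G$.

Let $\Omega$ be the ball $D^c_{1/2}\times O$ with corners rounded, and put
$$W_{i+1}=W_i\cup_{R\times\Omega}(T^k\times D^a\times\Omega).$$
A handle decomposition of $T^k$ expresses this as an attachment of handles of indices $a,\dots,a+k$. The stable tangent bundle of $W_{i+1}$ is obtained from $\tau W_i$ by gluing on a trivial bundle over $T^k\times D^a$ by means of the framing. The bundle $\xi$ on $W\cup_gK_{i+1}$ has the same form. We choose the framing so that the two gluings agree.

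**The system.** We first install the system $\Xi$ of Lemma 6 on $G\times Q$. Each modification in the proof of that lemma can be turned on gradually, by multiplying its bump function by a parameter in $[0,1]$. So $\Xi$ is connected to the standard system by a smooth path of $k$-systems that are standard near $\partial Q$. Run this path along an exterior collar of $\partial G$, inside the block. We may thus assume that the system equals $\Xi$ on $G\times Q$.

Let $\lambda:Q\to[0,1]$ be supported in the interior of the small block of Lemma 6. Choose it to depend only on the base coordinate of that block, and to equal $1$ on a smaller block $\Delta\times T^k$. Let $\mu(w,u)=\mu_1(w)\mu_2(u)$ be a bump function on $D^c\times D^2$, with $\mu_1=1$ near $\{|w|\le\frac12\}$ and $\mu_2=1$ near $\{|u|\le\frac12\}$.

Let $E$ be the standard $k$-system on the torus factor of $R$. On $R\times D^c\times Q$, the function $\sigma=\mu(1-\lambda)$ is annihilated by $E$ and by $\Xi$. By Lemma 1 we may replace $\Xi$ there by $(1-\sigma)\Xi+\sigma E$. Near $R\times\Omega$ the system is now
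$$(1-\lambda)E+\lambda\,\Xi .\tag{2}$$

The support of $\lambda$ lies in $\operatorname{int}O$, and we round the corners of $\Omega$ away from it. Then the fields $\lambda\Xi$ are tangent to $\partial\Omega$. Hence (2) also defines a $k$-system on the new boundary piece $T^k\times D^a\times\partial\Omega$. The formula does not depend on the collar coordinate on either side of $R\times\partial\Omega$. So the two pieces fit together to give a smooth $k$-system on $\partial W_{i+1}$.

**The new block.** Let
$$G'=\bigl(G\setminus(R\times\operatorname{int}D^c_{1/2})\bigr)\cup\bigl(T^k\times D^a\times\partial D^c_{1/2}\bigr).$$
Since $\Delta\times T^k\subset\operatorname{int}O$, the boundary $\partial W_{i+1}$ contains $G'\times\Delta\times T^k$. On this set $\lambda=1$, so it is a block with base $B_{i+1}=G'\times\Delta$.

Prolong $H$ so that it ends at a parallel copy $R\times\{w\}$ with $|w|=\frac12$. Both $K_i$ and $R\times[0,1]$ have dimension at most $h$, and $h+\dim R<\dim G$. By general position we may assume that $g_i$ and $H$ avoid $R$, and then that they avoid $R\times\operatorname{int}D^c_{1/2}$.

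The map $g_i$, the homotopy $H$ and the inclusion of $T^k\times D^a\times\{w\}$ together define $g_{i+1}:K_{i+1}\to G'\subset B_{i+1}$. Extend the homotopy from $g_i$ to $e_i|K_i$ over $K_{i+1}$, starting at $g_{i+1}$. Its end map and $e_i$ define $e_{i+1}$. This is the equivalence associated with a homotopy from $e_if$ to the attaching map of the core of the new handle, so it is simple. By the choice of framing, it pulls $\tau W_{i+1}$ back to $\xi$. This completes the induction. ∎

## 5. Spheres

We first construct substitutes for discs whose boundaries have large rank.

**Lemma 9.** *Let $k\ge1$ and let $d$ be a positive multiple of $2^k$. There is a parallelizable $d$-dimensional $(d/2)$-handlebody $U$ with $\chi(U)=1$ and $\operatorname{rank}\partial U\ge k$.*

*Proof.* For $k=1$ take $U=D^d$. Given $U$ for $(k,d)$, we construct $\widehat U$ for $(k+1,2d)$.

Let $A=\partial U$, with $k$-system $X$. Choose a disc $D\subset\operatorname{int}U$ on which the framing of $U$ is standard, and a reflection $\rho$ of $D$. Attach $A\times[0,1]\times D$ to $U\times U$ along the disjoint subsets $A\times D$ and $D\times A$ of its boundary, by
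$$(y,0,x)\mapsto(y,x),\qquad (y,1,x)\mapsto(\rho x,y).$$
Call the result $\widehat U$. A handle decomposition of $A$ shows that $\widehat U$ is a $d$-handlebody. Since $\chi(A)=0$, we have $\chi(\widehat U)=1$.

Frame $A\times[0,1]\times D$ using the identification $TA\oplus\mathbb R=TU|_A$. At one end this agrees with the product framing of $U\times U$. At the other end the two framings differ by the composite of three maps:

* the interchange of the two factors $\mathbb R^d$, which preserves orientation because $d$ is even;
* the reflection $\rho$;
* the reflection along the unit normal $\nu(y)\in S^{d-1}$ of $A$.

The map $S^{d-1}\to O(d)$ that sends a vector to the corresponding reflection is homotopic to a constant in $O(d+1)$, since it extends over a hemisphere of $S^d$. So the difference of the framings is homotopic to a constant in $SO(2d)$. Hence $\widehat U$ is parallelizable.

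Let $C=U\setminus\operatorname{int}D$. It is connected and $\chi(C)=0$, so it has a nowhere zero field $Y$ that points outward along the boundary. We have
$$\partial\widehat U=(A\times C)\ \cup\ (A\times[0,1]\times\partial D)\ \cup\ (C\times A).$$
On these pieces use $(X,Y)$, $(X,\partial_t)$ and $(X,-Y)$ respectively, with $X$ always acting on the factor $A$. In suitable collars they match at both ends of the middle piece. The first and last pieces meet along $A\times A$, where Lemma 3(a) joins their systems. This gives a $(k+1)$-system on $\partial\widehat U$. ∎

*Proof of Theorem A.* The case $k\le1$ is trivial. For $k\ge2$ we prove by induction that $S^n$ has a $k$-system with a block whenever $2^k$ is a proper divisor of $n+1$. Proposition 5 gives the case $k=2$.

Let $k\ge3$. Write $n+1=d+d'$ with $d$ and $d'$ positive multiples of $2^k$. Take $U,U'$ of dimensions $d,d'$ from Lemma 9. Let $D\subset\operatorname{int}U$ be a disc, and put $S=\partial D$ and $C=U\setminus\operatorname{int}D$. Let $Y$ be a nowhere zero field on $C$ that points outward along the boundary. Define $D',S',C',Y'$ in the same way for $U'$.

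Since $2^{k-1}$ is a proper divisor of $d$ and of $d'$, the spheres $S,S'$ have $(k-1)$-systems $X,X'$ with blocks.

**A boundary with a $k$-system.** Put
$$W=(U\times D')\cup(D\times U')\subset U\times U',$$
with corners smoothed. This manifold is parallelizable. It is obtained from the disc $D\times D'$ by attaching handles of index at most $\max(d,d')/2$. Its boundary is the union of four consecutive pieces:
$$\partial U\times D',\qquad C\times S',\qquad S\times C',\qquad D\times\partial U'.$$
On them use, respectively, a $k$-system of $\partial U$, the system $(X',Y)$, the system $(X,Y')$, and a $k$-system of $\partial U'$. Lemma 3 joins these across $\partial U\times S'$, $S\times S'$ and $S\times\partial U'$. Thus $\partial W$ has a $k$-system.

**Two blocks.** Choose a homotopy equivalence $K\to U$, where $K$ is a finite complex with one vertex and $\dim K\le d/2$. By general position, we may assume that its image lies in a compact codimension-zero submanifold $C_0\subset\operatorname{int}C$.

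The base of the block of $X'$ has dimension $d'-k\ge2$. So it contains a codimension-zero solid torus $S^1_\varphi\times\Delta$. Let $\lambda$ be a bump function on $C\times\Delta$ that equals $1$ on $C_0\times\Delta_0$, for a smaller disc $\Delta_0$. On $C\times S^1_\varphi\times\Delta\times T^{k-1}$, replace $Y$ by $(1-\lambda)Y+\lambda\partial_\varphi$. This field still commutes with $X'$ and is independent of it.

We obtain a block of the $k$-system with base $C_0\times\Delta_0$. We also obtain a map $g$ from $K$ to this base, which is a homotopy equivalence when regarded as a map to $U\times D'$. In the same way we obtain a disjoint block in $S\times C'$ and a map $g'$ from a complex $K'$ to its base, which is a homotopy equivalence to $D\times U'$.

**Surgery to a disc.** Let $K^+$ be the reduced cone on $K$, and put $h=d/2+1$. Since $\chi(K)=1$, the pair $(K^+,K)$ is $h$-admissible. For $k\ge3$ we have $2^{k-1}\ge k+1$ and $2^k\ge k+5$. Therefore
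$$h\ge k+2,\qquad n=d+d'-1\ge d+k+4=2h+k+2 .$$
Apply Theorem 8 to $g$, with $\xi$ trivial. The second block is unaffected. By symmetry we can then apply Theorem 8 to $g'$ and the reduced cone $K'^+$, with $d'/2+1$ in place of $h$.

The boundary of the resulting manifold $W^{++}$ has a $k$-system with a block, and
$$W^{++}\simeq\bigl((U\times D')\cup_gK^+\bigr)\ \cup\ \bigl((D\times U')\cup_{g'}K'^+\bigr).$$
Both terms are contractible, and so is their intersection $D\times D'$. Hence $W^{++}$ is contractible. Its handles have index at most $\max(d,d')/2+1\le n-2$, so its boundary is simply connected. By Smale's theorem [14], $W^{++}$ is diffeomorphic to $D^{n+1}$. Its boundary is therefore the standard sphere $S^n$. ∎

## 6. Handlebody boundaries and products

*Proof of Theorem B.* We may assume $k\ge1$. Choose a simple homotopy equivalence $L\to V$, where $L$ is a complex with one vertex and $\dim L\le h$. Let $\Gamma$ be its $1$-skeleton, and let $CT^k$ be the reduced cone on $T^k$ with its product cell structure. Put
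$$K=T^k\times\Gamma,\qquad K^+=(CT^k\times\Gamma)\cup_{\mathrm{pt}\times\Gamma}L .$$
The pair $(K^+,K)$ is $h$-admissible, since $h\ge k+2$ and both Euler characteristics vanish. The projection $K^+\to L\to V$ is a simple homotopy equivalence. Let $\xi$ be the pullback of $\tau V$ to $K^+$.

Thicken $\Gamma$ to a $1$-handlebody $N$ of dimension $n-2k-1\ge k+5$ with stable tangent bundle $\xi|_\Gamma$. Put $W=T^k\times N\times D^{k+2}$. The factor $T^k$ gives a $k$-system on $\partial W$.

Embed a second $k$-torus $T'$ in $S^{k+1}=\partial D^{k+2}$, with tubular neighbourhood $T'\times J$. Apply Lemma 1 with a bump function on $N\times J$. This changes the system to that of $T'$ on
$$T^k\times N_0\times J_0\times T',$$
where $N_0$ and $J_0$ are slightly shrunken copies of $N$ and $J$. This set is a block with base $T^k\times N_0\times J_0$.

The natural map $g$ from $K$ to this base is a simple homotopy equivalence when regarded as a map to $W$, and $g^*\tau W\cong\xi|_K$. Theorem 8 gives an $h$-handlebody $W^+$ with $\operatorname{rank}\partial W^+\ge k$. It also gives a simple homotopy equivalence $W^+\simeq V$ that respects stable tangent bundles. By (T3), $W^+$ is diffeomorphic to $V$. ∎

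*Proof of Corollary C.* (i) Apply Theorem B to $V=L\times D^{q+1}$ with $h=\max(\ell,k+2)$. The hypothesis on $n=\ell+q$ becomes the two inequalities $q\ge\ell+k+2$ and $\ell+q\ge3k+6$.

(ii) We may assume $k\ge2$. Write $p=a+c$, where $1\le a<2^{k+1}$ and $2^{k+1}$ divides $c$. Then $a$ is odd, $q\ge a+k+2$, and $a+q\ge3k+6$. By (i), $S^a\times S^q$ has a $k$-system. This settles the case $c=0$.

If $c>0$, then $S^{c-1}$ has a $k$-system by Theorem A. Write
$$S^p\times S^q=(S^a\times S^q\times D^c)\cup(D^{a+1}\times S^q\times S^{c-1}).$$
Use the first system on the first piece and the second system on the second piece. Interpolate between them on a collar of the common boundary by Lemma 1. ∎
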